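\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{An Online Pippenger--Spencer Theorem via Tree Recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic online algorithm that edge colors a hypergraph of bounded rank with $(1+o(1))\Delta$ colors under adversarial edge arrivals, provided that $\Delta=\omega(\log n)$ and all codegrees are $o(\Delta)$. Thus the Pippenger--Spencer theorem holds online. More generally, for codegree $\delta\Delta$, rank $k\le\delta^{-o(1)}$ and large $\Delta$, we show that the optimal number of colors for an online algorithm is $(1+o(1))\Delta/(1-\delta^{1/k})$. The algorithm uses a sampling rule that is exact on trees, and the analysis shows that a bounded amount of treelike behavior is enough for this rule to work.
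\end{abstract}

\maketitle

\section{Introduction}

Let $H=(V,E)$ be a hypergraph on $n\ge 2$ vertices in which every edge has at least $2$ and at most $k$ vertices. We call $k$ the \emph{rank}, and we allow parallel edges. An edge coloring of $H$ gives distinct colors to intersecting edges. If the maximum degree is $\Delta$, then $\Delta$ colors are necessary, and the greedy algorithm uses at most $k(\Delta-1)+1$. The theorem of Pippenger and Spencer \cite{PS89} states that $(1+o(1))\Delta$ colors suffice when $k$ is fixed and the \emph{codegree}, the largest number of edges through two distinct vertices, is $o(\Delta)$. This is the hypergraph counterpart of Vizing's theorem and a central consequence of R\"odl's nibble method.

The nibble needs to see the whole hypergraph. In the \emph{online} problem the algorithm knows only $V$, the rank, and the bounds on the degree and codegree. The edges arrive in an adversarial order, and each must be colored for good when it arrives. One may think of an edge as a job that needs up to $k$ resources at once, and of its color as a time slot. For graphs, Bar-Noy, Motwani, and Naor \cite{BMN92} conjectured that $(1+o(1))\Delta$ colors suffice online once $\Delta=\omega(\log n)$. Kulkarni, Liu, Sah, Sawhney, and Tarnawski \cite{KLSST22} were the first to beat greedy under edge arrivals, using tree recurrences and correlation decay. Blikstad, Svensson, Vintan, and Wajc then proved the conjecture \cite{BSVW24}, and later did so with a deterministic algorithm \cite{BSVW25}.

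\medskip

This leaves the question of whether the Pippenger--Spencer theorem itself holds online. We have not seen the question posed in print in this form, and for $k\ge3$ we know of no earlier algorithm that improves on the greedy ratio $k$ under adversarial arrivals. Our main result answers it.

\begin{theorem}\label{thm:main}
Fix $k\ge2$. There is a deterministic online algorithm that edge colors every hypergraph of rank $k$, maximum degree $\Delta=\omega(\log n)$ and codegree $o(\Delta)$ with $(1+o(1))\Delta$ colors.
\end{theorem}

Both hypotheses are needed already for $k=2$. No deterministic algorithm beats greedy when $\Delta$ is a small multiple of $\log n$ \cite{BMN92}. An odd complete graph of fixed order whose edges are all repeated equally often needs $(1+\Omega(1))\Delta$ colors even offline.

The rank does not have to be fixed, and we can say exactly what it costs. Logarithms are natural unless a base is shown.

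\begin{theorem}\label{thm:rank}
For every $\eps>0$ there is $\alpha>0$ such that the following holds whenever $2\le k\le\delta^{-\alpha}$. Consider $n$-vertex hypergraphs of rank $k$, maximum degree at most $\Delta$ and codegree at most $\delta\Delta$, and put
\[ C=\frac{\Delta}{1-\delta^{1/k}}. \]
\begin{enumerate}
\item[(a)] If $\Delta\ge\delta^{-15}\log n$, then a deterministic online algorithm uses at most $(1+\eps)C$ colors.
\item[(b)] If $\Delta\ge (k/\alpha)\log n$, then a randomized online algorithm uses at most $(1+\eps)C$ colors with probability at least $1-1/n$ against an oblivious adversary.
\item[(c)] If $\delta\Delta$ is a positive integer and $n\ge\exp(\delta^{-1/2})$, then every randomized online algorithm uses more than $(1-\eps)C$ colors with probability at least $1/2$ on some fixed input.
\end{enumerate}
\end{theorem}

For $n=\lceil\exp(\delta^{-1/2})\rceil$, the hypothesis of (c) implies that of (b), and it implies that of (a) once $\Delta\ge\delta^{-16}$. So the bounds match. We have $C\sim\Delta$ exactly when $k=o(\log(1/\delta))$, and $C\sim k\Delta/\log(1/\delta)$ when $k=\omega(\log(1/\delta))$. For linear hypergraphs (codegree $1$), parts (b) and (c) give the answer $(1+o(1))\Delta/(1-\Delta^{-1/k})$ for all $k\le\Delta^{o(1)}$.

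In outline, our proof resembles that of \cite{KLSST22}: take the sampling rule that is exactly right on a tree, write down its tree recurrence, and show that the correlations of the actual instance are too weak to disturb it. We evaluate the recurrence along the actual run of the algorithm, an idea we take from \cite{BSVW24}. The new step is to show that the rule works as soon as products of at most $3k$ vertex weights have their tree values on average. There are so few such conditions that a deterministic algorithm can maintain all of them.

\medskip

We add two remarks. First, the deterministic algorithm is explicit and performs $(n\Delta)^{O(k)}$ arithmetic operations per edge. Second, the same argument rounds fractional matchings online, with no assumption on $n$. This is an online form of the Frankl--R\"odl--Pippenger theorem in the version of Kahn \cite{Kahn96b}.

\begin{theorem}\label{thm:rounding}
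Suppose that an oblivious adversary presents edges $e$ of a hypergraph of rank $k$ together with values $x_e\ge0$, where $\sum_{e\ni v}x_e\le1$ and $\sum_{e\supseteq\{u,v\}}x_e\le\delta$ for all distinct $u,v$. Given $k$ and $\delta$, a randomized online algorithm can select a matching $M$ with
\[ \P[e\in M]\ge\big(1-18\,\delta^{1/(k+3)}\big)x_e\qquad\text{for every }e. \]
For every $\eps>0$ there is $\alpha>0$ such that, if $2\le k\le\delta^{-\alpha}$, it can instead guarantee $\P[e\in M]\ge(1-\eps)(1-\delta^{1/k})x_e$ for every $e$.
\end{theorem}

\subsection*{Outline}
Section~\ref{sec:overview} explains the argument informally, and Section~\ref{sec:history} discusses earlier work. Sections~\ref{sec:reduction} and~\ref{sec:algorithm} prove Theorem~\ref{thm:main}, Theorem~\ref{thm:rank}(a),(c) and Theorem~\ref{thm:rounding}. Section~\ref{sec:conclusions} lists open problems. Appendix~\ref{sec:peeling} proves Theorem~\ref{thm:rank}(b).

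\section{Techniques and Proof Overview}\label{sec:overview}

This section is informal, and the proofs do not rely on it. We first look at one color class. The goal is then to build a matching online that contains each edge $e$ with probability about $x_e$, where $x_e$ is the reciprocal of the number of colors.

\subsection*{Online matching on hypertrees}
Let $\ell_v$ be the total value of the edges that have arrived at $v$ so far. If each of them was matched with the right probability, then $v$ is free with probability $1-\ell_v$. On a hypertree the vertices of a new edge $e$ lie in different components, so these events are independent. Hence, when all vertices of $e$ are free, we should match $e$ with probability
\begin{equation}\label{eq:treerule}
\frac{x_e}{\prod_{v\in e}(1-\ell_v)} .
\end{equation}
For $k=2$ this is the rule of \cite{KLSST22}. If $x_e\le\delta$ and all loads are at most $\ell$, then \eqref{eq:treerule} is a probability provided that $(1-\ell)^k\ge\delta$. This is the source of the quantity $1-\delta^{1/k}$.

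\subsection*{The tree recurrence and its threshold}
Away from trees, the probability that a vertex is free has some relative error. The recurrence of \cite{KLSST22} describes how this error moves up one level of a treelike neighborhood. In rank $k$ its linearization multiplies the error by $-(k-1)\log\frac1{1-\ell}$. Errors therefore shrink only for $\ell<1-e^{-1/(k-1)}$. For graphs this gives the ratio $e/(e-1)$, but for large $k$ it gives about $k-\frac12$, which is barely better than greedy.

\subsection*{Evaluating the recurrence along the run}
As in \cite{BSVW24}, we replace $1-\ell_v$ in \eqref{eq:treerule} by the product $F_v$ of the rejection probabilities that the algorithm actually used at $v$. Give $v$ the \emph{weight} $a_v=1/F_v$ if it is free and $a_v=0$ otherwise, so that $e$ is matched with probability $x_e\prod_{v\in e}a_v$. While $v$ is free, the tree recurrence now reads
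\begin{equation}\label{eq:informal}
F_v=1-\sum_{f\ni v}x_f\prod_{u\in f\setminus\{v\}}a_u ,
\end{equation}
with the weights taken at the arrival of $f$. Each weight has mean $1$ whatever odds are used further down the tree, so errors in the mean no longer propagate. The remaining danger is that some $F_v$ becomes too small.

\subsection*{Correlation decay}
The second moment of the sum in \eqref{eq:informal} involves only two edges at $v$, together with the edge whose probability we are estimating. So it suffices that products of at most $3k$ distinct weights have mean close to $1$. On a tree, the relevant weights would be independent. In general, a product gains a bias only from edges that contain two of its vertices, and the codegree bound makes the total value of these edges small. In this way small codegree takes over the role that high girth plays in \cite{KLSST22}, and we do not need their subsampling step.

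\subsection*{The palette as a sample space}
To color deterministically, we keep one run of the matching procedure for each color and read ``mean'' as ``average over the palette''. There are only $(n\Delta)^{O(k)}$ products to control, counting all those that the adversary might make relevant in the future. A random choice of color would let each average stray with probability exponentially small in $\Delta$. Thus for $\Delta=\omega(\log n)$ a potential function keeps all of them close to $1$.

\subsection*{Hypertrees are the worst case}
For the lower bound we grow a forest in layers, attaching each new edge to $k-1$ random earlier vertices. Once a color appears at slightly more than a $1-\delta^{1/k}$ fraction of the earlier vertices, almost no new vertex can receive it. So no color serves a much larger fraction of the vertices overall.

\section{A Short History of the Problem}\label{sec:history}

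Earlier work has treated hypergraphs offline and graphs online.

\subsection*{Offline coloring of hypergraphs}
R\"odl \cite{Rodl85} introduced the nibble to construct approximate designs. Frankl and R\"odl \cite{FR85} and Pippenger extended it to nearly perfect matchings in regular hypergraphs of small codegree, and Pippenger and Spencer \cite{PS89} to edge colorings. Kahn proved versions for lists \cite{Kahn96a} and for fractional matchings \cite{Kahn96b}. For fixed $k$, Molloy and Reed \cite{MR00} bounded the excess over $\Delta$ by $O(\Delta\delta^{1/k}\log^4(1/\delta))$. Alon, Bollob\'as, Kim, and Vu \cite{ABKV03} studied growing rank and showed that almost perfect covers can cease to exist when $k$ is of order $\log\Delta$. Greedy finds a nearly perfect matching if the edges come in \emph{random} order \cite{Spencer95,RT96}.

\subsection*{Online coloring of graphs}
After \cite{BMN92}, the bound $(1+o(1))\Delta$ was obtained for random-order arrivals \cite{BGW21} and for one-sided vertex arrivals in bipartite graphs \cite{CPW19}. The latter paper also gave the reduction from coloring to matching that we adapt in Appendix~\ref{sec:peeling}. For adversarial edge arrivals, \cite{KLSST22} obtained $(\frac e{e-1}+o(1))\Delta$ colors and \cite{BSVW24} obtained $(1+o(1))\Delta$. The thresholds $\Delta=\omega(\log n)$ for deterministic algorithms and $\Delta=\omega(\sqrt{\log n})$ for randomized ones are from \cite{BSVW25}.

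For simple graphs, Theorem~\ref{thm:main} is due to \cite{BSVW25}, and Theorem~\ref{thm:rounding} is due to \cite{BSVW24} with a better exponent. Our matching procedure is the hypergraph form of the one in \cite{BSVW24}, and running it for all colors in parallel is the approach of \cite{BSVW25}. The analyses differ. For graphs, the sum in \eqref{eq:informal} is a martingale, and those papers prove tail bounds for it. For hypergraphs it is not a martingale, and we use only its second moment.

\medskip

Similar weights drive Martinsson's fractional coloring of triangle-free degenerate graphs \cite{Mar25}, which is analyzed by biasing the process with the weight of one vertex. We bias in the same way in Lemma~\ref{lem:treelike}. Our layered lower bound is close in spirit to the uniform attachment construction of Allen, Dhawan, and Noel \cite{ADN26}.

\section{Reduction to Treelike Correlations}\label{sec:reduction}

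Fix $k\ge2$ and $\delta,\eta,\sigma\in(0,1)$ with $\eta+\sigma<1$, and put
\[ \gamma=\delta\eta^{-k},\qquad \beta=20k^2\gamma,\qquad \kappa=\frac{400k^3\gamma}{\sigma^2}. \]
We assume that $\kappa\le1$. In particular $\beta\le\kappa\le1$ and $k\gamma\le\sigma/4$. We consider a sequence of edges $e_1,e_2,\dots$ with values $x_e\ge0$ that is \emph{admissible}, meaning that
\begin{equation}\label{eq:admissible}
\sum_{e\ni v}x_e\le1-\eta-\sigma\qquad\text{and}\qquad\sum_{e\supseteq\{u,v\}}x_e\le\delta
\end{equation}
for all distinct $u,v\in V$. Parallel edges count as different edges. Every edge has two vertices, so $x_e\le\delta$.

\begin{algorithm}[ht]
\caption{Builds a matching online, leaving the decisions in line~\ref{line:decide} unspecified.\label{alg:matching}}
$M\leftarrow\emptyset$, and $F_v\leftarrow1$ for all $v\in V$\;
\For{each arriving edge $e$}{
  \eIf{every $v\in e$ is uncovered by $M$ and has $F_v\ge\eta$}{$p_e\leftarrow x_e/\prod_{v\in e}F_v$\;}{$p_e\leftarrow0$\;}
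  Decide whether to add $e$ to $M$; adding it is allowed only if $p_e>0$\label{line:decide}\;
  $F_v\leftarrow(1-p_e)F_v$ for all $v\in e$\;
}
\end{algorithm}

A \emph{run} is an execution of Algorithm~\ref{alg:matching} with arbitrary allowed decisions. Let $F_v(t)$ be the value of $F_v$ after $t$ edges. The \emph{weight} $a_v(t)$ is $0$ if $v$ is covered after $t$ edges and $1/F_v(t)$ otherwise. For $v\in f=e_s$ we write
\[ B_{f,v}=\prod_{u\in f\setminus\{v\}}a_u(s-1). \]

\begin{lemma}[Tree recurrence]\label{lem:recurrence}
In every run, $p_e\le x_e\eta^{-k}\le\gamma$ for all $e$, and every product of at most $k$ weights is at most $2\eta^{-k}$. Moreover, for all $v$ and $t$,
\begin{equation}\label{eq:recurrence}
F_v(t)\ge1-\sum_{s\le t:\ v\in e_s}x_{e_s}B_{e_s,v}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $p_e$ holds because $p_e=0$ unless $F_v\ge\eta$ for all $v\in e$. It follows that $F_v\ge\eta(1-\gamma)$ at all times. Since $(1-\gamma)^k\ge1-k\gamma\ge1/2$, the bound on products follows. When an edge $f\ni v$ arrives, $F_v$ decreases by $F_vp_f$. This equals $x_fB_{f,v}$ if $p_f>0$, and it equals $0$ otherwise. Summing gives \eqref{eq:recurrence}.
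\end{proof}

The next definition records the only property of trees that we use.

\begin{definition}[Treelike distribution]\label{def:treelike}
A \emph{monomial} is a product $\prod_{u\in S}a_u(t_u)$ over a set $S$ of at most $3k$ vertices, with one time $t_u$ for each vertex. A probability distribution on runs, all on the same sequence of edges and values, is \emph{treelike up to time $t$} if every monomial with all $t_u\le t$ has expectation in $[1-\beta,1+\beta]$.
\end{definition}

\begin{lemma}[Treelike distributions have the right marginals]\label{lem:treelike}
If a distribution on runs is treelike up to time $t-1$, then the edge $e=e_t$ satisfies
\[ (1-\kappa)x_e\le\E[p_e]\le(1+\beta)x_e . \]
\end{lemma}

\begin{proof}
Let $A=\prod_{v\in e}a_v(t-1)$. Then $p_e=x_eA$ if $F_v(t-1)\ge\eta$ for all $v\in e$, and $p_e=0$ otherwise. As $A$ is a monomial, the upper bound follows, and also
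\begin{equation}\label{eq:union}
\E[p_e]\ge x_e\Big(1-\beta-\sum_{v\in e}\E\big[A\cdot\one[F_v(t-1)<\eta]\big]\Big).
\end{equation}
Fix $v\in e$ and write $B_f=B_{f,v}$. Let $\mathcal F$ be the set of earlier edges $f$ with $f\cap e=\{v\}$, and let
\[ Y=\sum_{f\in\mathcal F}x_f(B_f-1). \]
Every other earlier edge at $v$ contains a second vertex of $e$. These edges have total value at most $k\delta$, so they contribute at most $2k\delta\eta^{-k}=2k\gamma\le\sigma/2$ to the sum in \eqref{eq:recurrence}. By \eqref{eq:admissible} we get $F_v(t-1)\ge\eta+\sigma/2-Y$. Hence $F_v(t-1)<\eta$ forces $Y>\sigma/2$, and
\begin{equation}\label{eq:chebyshev}
\E\big[A\cdot\one[F_v(t-1)<\eta]\big]\le\frac4{\sigma^2}\E[AY^2]
=\frac4{\sigma^2}\sum_{f,f'\in\mathcal F}x_fx_{f'}\,\E\big[A(B_f-1)(B_{f'}-1)\big].
\end{equation}

Suppose first that $f\cap f'=\{v\}$, so that $e,f,f'$ form a star. The sets $e$, $f\setminus\{v\}$ and $f'\setminus\{v\}$ are disjoint. Thus $AB_fB_{f'}$, $AB_f$, $AB_{f'}$ and $A$ are all monomials, and the expectation in \eqref{eq:chebyshev} is at most $4\beta$. The sum of $x_fx_{f'}$ over these pairs is at most $1$.

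Now suppose that $|f\cap f'|\ge2$, which includes the case $f=f'$. By Lemma~\ref{lem:recurrence},
\[ (B_f-1)(B_{f'}-1)\le B_fB_{f'}+1\le2\eta^{-k}B_f+1 . \]
Since $AB_f$ and $A$ are monomials, the expectation is at most $(2\eta^{-k}+1)(1+\beta)\le6\eta^{-k}$. For each $f$, the edges $f'$ of this kind have total value at most $k\delta$. So the sum of $x_fx_{f'}$ over these pairs is at most $k\delta$.

Together, $\E[AY^2]\le4\beta+6k\gamma$. The quantity subtracted from $1$ in \eqref{eq:union} is therefore at most
\[ \beta+\frac{4k(4\beta+6k\gamma)}{\sigma^2}\le\frac{17k\beta+24k^2\gamma}{\sigma^2}\le\kappa. \qedhere \]
\end{proof}

\section{The Algorithms and Correlation Decay}\label{sec:algorithm}

It remains to produce treelike distributions. We keep the notation and assumptions of Section~\ref{sec:reduction}, and we begin with the effect of one edge on a product of weights.

\begin{lemma}[Single step]\label{lem:step}
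The arrival of $e$ does not change the weights outside $e$. It multiplies the product of the weights of any $j\ge1$ vertices of $e$ by
\[ \chi=\one[e\text{ is not added}]\,(1-p_e)^{-j}. \]
If $e$ is not added, then $1\le\chi\le1+2kx_e\eta^{-k}$. If $e$ is added with probability $p_e$, then
\[ 1\le\E[\chi]\le1+2\binom j2x_e\eta^{-k}. \]
Furthermore, every set $S$ of at most $3k$ vertices satisfies
\begin{equation}\label{eq:pairs}
\sum_e2\binom{|S\cap e|}2x_e\eta^{-k}\le9k^2\gamma .
\end{equation}
\end{lemma}

\begin{proof}
The formula for $\chi$ follows from the update rule, and it gives $\E[\chi]=(1-p_e)^{-(j-1)}$. For $0\le i\le k$ we have $ip_e\le k\gamma\le1/2$, so $(1-p_e)^{-i}\le1/(1-ip_e)\le1+2ip_e$. Both bounds follow, using $p_e\le x_e\eta^{-k}$ and $j-1\le\binom j2$. For \eqref{eq:pairs}, sum the second inequality in \eqref{eq:admissible} over the at most $9k^2/2$ pairs in $S$.
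\end{proof}

The \emph{random run} adds each edge $e$ with probability $p_e$, using fresh randomness.

\begin{lemma}[Correlation decay]\label{lem:decay}
On a fixed admissible sequence, the random run is treelike up to every time.
\end{lemma}

\begin{proof}
Fix a monomial and let $m(t)=\prod_{u\in S}a_u(\min(t,t_u))$, so that $m(0)=1$. By Lemma~\ref{lem:step},
\[ \E[m(t-1)]\le\E[m(t)]\le\Big(1+2\binom{|S\cap e_t|}2x_{e_t}\eta^{-k}\Big)\E[m(t-1)]. \]
By \eqref{eq:pairs}, the expectation of the monomial lies in $[1,\exp(9k^2\gamma)]$. Finally $\exp(9k^2\gamma)\le1+\beta$, because $9k^2\gamma\le1$.
\end{proof}

We now choose the parameters. It is enough to prove the statements involving $\eps$ for $\eps\le1/10$ and with $O(\eps)$ in place of $\eps$. The hypothesis $2\le k\le\delta^{-\alpha}$ implies $\delta\le2^{-1/\alpha}$. So if $K,a,b>0$ depend only on $\eps$, then $Kk^a\delta^b\le1$ once $\alpha$ is small enough. We use finitely many inequalities of this form without further comment. Put
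\[ \rho=1-\delta^{1/k}\ge1-e^{-1/k}\ge\frac1{2k}. \]
The function $s\mapsto1-\delta^{s/k}$ is concave and vanishes at $0$. Hence
\begin{equation}\label{eq:concave}
1-\delta^{s/k}\ge s\rho\quad(0\le s\le1),\qquad\qquad 1-\delta^{s/k}\le s\rho\quad(s\ge1).
\end{equation}
With the choice
\begin{equation}\label{eq:parameters}
\eta=\delta^{(1-\eps)/k},\qquad\sigma=\eps\rho,
\end{equation}
we obtain $\gamma=\delta^\eps$ and
\begin{equation}\label{eq:consequences}
1-\eta-\sigma\ge(1-2\eps)\rho,\qquad\kappa\le\frac{1600k^5\delta^\eps}{\eps^2}\le\frac\eps{4k}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Multiply all values by $1-\eta-\sigma$, which makes the sequence admissible, and output the matching of the random run. Lemmas~\ref{lem:treelike} and~\ref{lem:decay} give
\[ \P[e\in M]=\E[p_e]\ge(1-\kappa)(1-\eta-\sigma)x_e . \]
With the parameters \eqref{eq:parameters}, this is at least $(1-3\eps)\rho x_e$, which proves the second statement. For the first, take
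\[ \eta=\sigma=(400k^3\delta)^{1/(k+3)}\le6\,\delta^{1/(k+3)}. \]
We may assume $\eta<1/3$, since otherwise the claim is empty. Then $\kappa=\eta$, and the bound is at least $(1-3\eta)x_e$.
\end{proof}

\subsection{Keeping the palette treelike}\label{sec:palette}

We turn to Theorem~\ref{thm:rank}(a), using the parameters \eqref{eq:parameters}. Let
\[ q=\Big\lceil\frac\Delta{1-\eta-\sigma}\Big\rceil,\qquad x=\frac1{(1+\beta)q},\qquad\zeta=\frac\eps{2k},\qquad\lambda=\delta^{12}\Delta . \]
Give every edge the value $x$. The degree and codegree bounds make the sequence admissible. We maintain $q$ runs of Algorithm~\ref{alg:matching}, one for each color $c\in[q]$, and we mark the variables of run $c$ with a superscript. Each edge is added in at most one run.

The \emph{lottery} for an edge $e$ has outcome $c$ with probability $p_e^c$, and outcome \emph{blank} with the remaining probability. Outcome $c$ means that $e$ is added in run $c$. Lemma~\ref{lem:invariant} will show that the lottery is well defined.

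\begin{definition}[Tests]
A \emph{test} $\tau$ consists of a set $S$ of at most $3k$ vertices and an index $j_u\in\{0,\dots,\Delta\}$ for each $u\in S$. A vertex $u\in S$ is \emph{live} while fewer than $j_u$ edges containing it have been processed, and \emph{frozen} afterwards. Let $m_\tau^c(t)$ be the product, in run $c$ after $t$ edges, of the current weights of the live vertices and the weights that the frozen vertices had when they froze. Put
\[ Z_\tau(t)=\frac1q\sum_{c\in[q]}m_\tau^c(t). \]
\end{definition}

The weight of $u$ changes only when an edge containing $u$ arrives. So the products $m_\tau^c(t)$ are exactly the monomials with all times at most $t$. Consequently, the uniform distribution on the $q$ runs is treelike up to time $t$ if and only if $|Z_\tau(t)-1|\le\beta$ for every test $\tau$.

Write $\E_t$ for expectation over the lottery for $e_t$, with everything earlier fixed, and let
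\[ \xi_\tau(t)=Z_\tau(t)-\E_t[Z_\tau(t)]. \]
Let $d_v(t)$ be the number of edges at $v$ among the first $t$, and let $U_v(t)$ be the number of these whose outcome was blank. Our potential is
\[ \Phi(t)=\sum_\tau\Big(\prod_{s\le t}\big(1+\lambda\xi_\tau(s)\big)+\prod_{s\le t}\big(1-\lambda\xi_\tau(s)\big)\Big)+\sum_{v\in V}2^{U_v(t)}(1+\zeta)^{-d_v(t)} . \]

\begin{algorithm}[ht]
\caption{Colors the edges deterministically.\label{alg:coloring}}
\For{each arriving edge $e_t$}{
  Compute $p_{e_t}^c$ for every $c\in[q]$\;
  Among the outcomes of the lottery that have positive probability, choose one that minimizes $\Phi(t)$, and update all $q$ runs accordingly\;
  \eIf{the outcome is a color $c$}{Give $e_t$ the color $c$\;}{Give $e_t$ the smallest color above $q$ that is unused at all its vertices\;}
}
\end{algorithm}

There are at most $(n(\Delta+1)+1)^{3k}\le(2n\Delta)^{3k}$ tests, so $\Phi(0)\le(2n\Delta)^{4k}$. The hypothesis $\Delta\ge\delta^{-15}\log n$ gives $\log n\le\delta^{14}\Delta$. It also gives $\Delta\ge\delta^{-15}/2$, and hence $\log(2\Delta)\le\delta^{14}\Delta$. Therefore
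\begin{equation}\label{eq:phizero}
\log\Phi(0)\le8k\delta^{14}\Delta\le\tfrac12\delta^{13}\Delta .
\end{equation}

\begin{lemma}[Invariant]\label{lem:invariant}
For every $t$, the first $t$ steps of Algorithm~\ref{alg:coloring} are well defined, all summands of $\Phi(t)$ are positive, $\Phi(t)\le\Phi(0)$, and $|Z_\tau(t)-1|\le\beta$ for every test $\tau$.
\end{lemma}

\begin{proof}
We use induction on $t$. For $t=0$ all weights equal $1$. Suppose that the claim holds at all times before $t$, and let $e=e_t$.

\emph{The lottery.} The uniform distribution on the runs is treelike up to time $t-1$, so Lemma~\ref{lem:treelike} gives
\[ \frac{1-\kappa}{1+\beta}\le\sum_{c\in[q]}p_e^c\le1 . \]
Thus the lottery is well defined. By \eqref{eq:consequences}, its outcome is blank with probability at most $\kappa+\beta\le2\kappa\le\zeta$.

\emph{The step size.} We have $\eta^{-k}\le1/\delta$, so every monomial is at most $8\delta^{-3}$ by Lemma~\ref{lem:recurrence}. In any outcome, $e$ is added in at most one run. In every other run, $m_\tau^c$ is multiplied by a factor in $[1,1+2kx/\delta]$, by Lemma~\ref{lem:step}. Since $x\le1/q\le1/\Delta$,
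\[ |Z_\tau(t)-Z_\tau(t-1)|\le8\delta^{-3}\Big(\frac1q+\frac{2kx}\delta\Big)\le\frac{24k\delta^{-4}}\Delta . \]
Hence $|\xi_\tau(t)|\le48k\delta^{-4}/\Delta\le\delta^{-5}/\Delta$, that is, $|\lambda\xi_\tau(t)|\le\delta^7\le1/2$. In particular, all summands of $\Phi(t)$ are positive. The same bound holds for the earlier steps.

\emph{The potential.} We have $\E_t[\xi_\tau(t)]=0$. For $v\in e$ we also have $\E_t[2^{U_v(t)}]\le(1+\zeta)2^{U_v(t-1)}$. So $\E_t[\Phi(t)]\le\Phi(t-1)$, and the chosen outcome satisfies $\Phi(t)\le\Phi(t-1)\le\Phi(0)$.

\emph{The tests.} Fix a test $\tau$ with vertex set $S$. Each of its two products in $\Phi(t)$ is at most $\Phi(0)$. We have $\xi_\tau(s)=0$ unless $e_s$ meets $S$, which happens at most $3k\Delta$ times. Take logarithms and use $\log(1+y)\ge y-y^2$ for $|y|\le1/2$. With \eqref{eq:phizero} this gives
\[ \lambda\Big|\sum_{s\le t}\xi_\tau(s)\Big|\le\log\Phi(0)+3k\Delta\,\delta^{14}\le\delta^{13}\Delta, \]
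so $|\sum_{s\le t}\xi_\tau(s)|\le\delta$. Next, in the lottery for $e_s$, run $c$ adds $e_s$ with probability exactly $p_{e_s}^c$. Apply Lemma~\ref{lem:step} to the live vertices in $e_s$, and use $Z_\tau(s-1)\le1+\beta\le2$. We find
\[ 0\le\E_s[Z_\tau(s)]-Z_\tau(s-1)\le4\binom{|S\cap e_s|}2x\eta^{-k}. \]
By \eqref{eq:pairs}, these terms sum to at most $18k^2\gamma$. As $Z_\tau(0)=1$ and $\delta\le\gamma$, we conclude that $|Z_\tau(t)-1|\le\delta+18k^2\gamma\le\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}(a)]
Each run builds a matching, so Algorithm~\ref{alg:coloring} produces a proper coloring. By Lemma~\ref{lem:invariant}, $2^{U_v(t)}\le(1+\zeta)^\Delta\Phi(0)$ for all $v$ and $t$. With \eqref{eq:phizero} this gives
\[ U_v(t)\le\tfrac32\zeta\Delta+\delta^{13}\Delta\le\frac{\eps\Delta}k . \]
So the blank edges receive at most $\eps\Delta$ colors above $q$. By \eqref{eq:consequences}, the total number of colors is at most
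\[ \frac\Delta{(1-2\eps)\rho}+1+\eps\Delta\le(1+5\eps)\frac\Delta\rho. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu=o(\Delta)$ be the bound on the codegree, and put
\[ \delta=\max\big(\mu/\Delta,\ (\log n/\Delta)^{1/15}\big)=o(1). \]
For every fixed $\eps>0$ the hypotheses of Theorem~\ref{thm:rank}(a) eventually hold, and $\delta^{1/k}=o(1)$. Letting $\eps$ tend to $0$ slowly proves the theorem.
\end{proof}

\subsection{Tightness of the bound}\label{sec:tight}

The hard inputs are hyperforests in which every edge is repeated $\delta\Delta$ times.

\begin{proof}[Proof of Theorem~\ref{thm:rank}(c)]
Put $\mu=\delta\Delta$, $D=\lfloor1/\delta\rfloor-1$, $L=\lceil2k/\eps\rceil$ and $R=2kDL$. We describe a random input that is chosen independently of the algorithm.

The input has layers $V_1,\dots,V_L$ with $|V_j|=R^{L-j}$, which are processed in order. For each $w\in V_j$ we do the following $D$ times: select $k-1$ vertices, and present $\mu$ copies of the edge formed by $w$ and these vertices. We say that these edges are \emph{created for} $w$. For $j=1$, the selected vertices are new vertices outside all layers. For $j\ge2$, each selection picks a uniformly random $i<j$ and then a uniformly random vertex of $V_i$ that has not been selected before.

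The number of selections from $V_i$ is at most
\[ kD\sum_{j>i}|V_j|\le\frac{2kD|V_i|}R=\frac{|V_i|}L, \]
so the process is well defined. Each vertex is selected at most once. Hence the codegree is at most $\mu$ and the maximum degree is at most $(D+1)\mu\le\Delta$. There are at most $R^L\le\exp(\delta^{-1/2})$ vertices, and we add isolated vertices to reach $n$.

Suppose that on every fixed input the algorithm uses at most $q$ colors with probability at least $1/2$. Name the colors $1,2,\dots$ in order of first use. A vertex $w$ \emph{owns} a color $c$ if $c$ appears on an edge created for $w$. Let $f_j(c)$ be the fraction of $V_j$ that owns $c$. Let $\bar f_j(c)=\frac1j\sum_{i\le j}f_i(c)$, with $\bar f_0(c)=0$. Put
\[ \varphi=\delta^{(1+\eps)/(k-1)},\qquad\theta=1-\varphi+1/L . \]

Fix $j\ge2$ and condition on everything that happens before layer $j$. Given any earlier selections in layer $j$, the next selected vertex owns $c$ with probability at least $\bar f_{j-1}(c)-1/L$. An edge can receive $c$ only if none of its selected vertices owns $c$. So if $\bar f_{j-1}(c)\ge\theta$, then each $w\in V_j$ owns $c$ with probability at most $D\varphi^{k-1}\le\delta^\eps$. Therefore
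\[ X=\sum_{c\le q}\sum_{j\le L}f_j(c)\,\one[\bar f_{j-1}(c)\ge\theta]\qquad\text{satisfies}\qquad\E[X]\le qL\delta^\eps . \]
For the remaining terms, fix $c$ and let $j^*\le L$ be the last index with $\bar f_{j^*-1}(c)<\theta$. Then
\[ \sum_{j\le L}f_j(c)\,\one[\bar f_{j-1}(c)<\theta]\le(j^*-1)\bar f_{j^*-1}(c)+1\le\theta L+1 . \]

By Markov's inequality, with probability at least $1/2-1/3$ we have $X\le3qL\delta^\eps$ and the algorithm uses at most $q$ colors. In that event every vertex of every layer owns exactly $D\mu\ge(1-2\delta)\Delta$ colors in $[q]$. Adding the two bounds and dividing by $L$ gives
\[ (1-2\delta)\Delta\le q\big(1-\varphi+2/L+3\delta^\eps\big)\le q\,(1-\varphi+3\eps\rho), \]
where we used $\rho\ge1/(2k)$.

If $k\ge1+1/\eps$, then \eqref{eq:concave} gives $1-\varphi\le(1+\eps)^2\rho\le(1+3\eps)\rho$. Otherwise $k$ is bounded in terms of $\eps$, so $\rho\ge1-\eps$ and $1-\varphi\le1\le(1+3\eps)\rho$. In both cases
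\[ q\ge\frac{(1-2\delta)\Delta}{(1+6\eps)\rho}>(1-7\eps)\frac\Delta\rho. \qedhere \]
\end{proof}

\section{Conclusions and Open Problems}\label{sec:conclusions}

We have shown that, for online edge coloring, a hypergraph of small codegree is asymptotically no harder than a hypertree with repeated edges. For bounded rank this gives the Pippenger--Spencer bound with a deterministic algorithm. Three questions remain.

First, we have not determined the lower-order term for fixed $k$. The tree rule \eqref{eq:treerule} suggests a relative loss of order $\delta^{1/k}$, which would match the offline bound of \cite{MR00} up to logarithmic factors. Theorem~\ref{thm:rounding} gives only $\delta^{1/(k+3)}$.

Second, our conditions on $\Delta$ can probably be weakened. We made no attempt to optimize the exponent $15$, and we do not know whether the exact constant for linear hypergraphs of rank $k\ge\log\Delta$ can be achieved deterministically. We also expect that, for fixed $k$, randomized algorithms need only $\Delta=\omega(\sqrt{\log n})$, as they do for graphs \cite{BSVW25}. Our argument does not show this.

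Third, the formula in Theorem~\ref{thm:rank} must fail when $k$ is as large as $1/\delta$. A projective plane is linear and has $k=\Delta$, yet it needs about $k\Delta$ colors. It would be interesting to find the answer for $k=\delta^{-a}$ with $0<a<1$, where short cycles are no longer negligible.

\appendix

\section{Oblivious Adversaries}\label{sec:peeling}

We deduce Theorem~\ref{thm:rank}(b) from Theorem~\ref{thm:rounding} by removing one matching at a time, as Cohen, Peng, and Wajc \cite{CPW19} did for graphs. We include the argument because the rank is allowed to grow. We may assume $\delta\Delta\ge1$, since otherwise there are no edges. Put $r=(1-2\eps)\rho$.

\begin{lemma}\label{lem:oneround}
Let $D\ge\eps\Delta/k$. On any fixed input of rank $k$, maximum degree at most $D$ and codegree at most $\delta\Delta$, a randomized online algorithm matches every edge with probability at least $r/D$.
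\end{lemma}

\begin{proof}
Give every edge the value $1/D$. The total value on a pair of vertices is at most $k\delta/\eps\le\delta^{1-\eps}$. Apply the second statement of Theorem~\ref{thm:rounding} with $\delta^{1-\eps}$ in place of $\delta$, which is allowed if our $\alpha$ is small enough. By \eqref{eq:concave}, every edge is matched with probability at least $(1-\eps)^2\rho/D\ge r/D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}(b)]
Let $D_i=(1+\eps)\Delta-(1-2\eps)ri$, and let $N$ be the largest integer with $D_N\ge\eps\Delta/k$. Then
\[ N\le\frac{(1+\eps)\Delta}{(1-2\eps)^2\rho}\le4k\Delta,\qquad D_N\le\frac{\eps\Delta}k+1 . \]
Put $H_0=H$. For $0\le i<N$, round $i$ applies Lemma~\ref{lem:oneround} with $D=D_i$ to $H_i$, using fresh randomness. It stops matching if its input ever exceeds the degree bound. The matched edges receive a new color, and the other edges form $H_{i+1}$. Finally, $H_N$ is colored greedily with further colors. This is an online algorithm, since each arriving edge can be offered to the rounds in order. The input of round $i$ is independent of the randomness of that round.

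Let $d_i(v)$ be the degree of $v$ in $H_i$. If $d_i(v)\le D_i$ for all $v$ and all $i\le N$, then we use at most $N+kD_N\le(1+O(\eps))\Delta/\rho$ colors. It remains to bound the probability that this condition fails.

Call round $j$ \emph{critical} for $v$ if $H_j$ has maximum degree at most $D_j$ and $d_j(v)>D_j/(1+\eps)$. Let $X_j(v)=0$ if round $j$ is critical for $v$ and leaves $v$ uncovered, and let $X_j(v)=1$ otherwise. A matching contains at most one edge at $v$. So by Lemma~\ref{lem:oneround}, given all earlier rounds, $X_j(v)=1$ with probability at least $r/(1+\eps)\ge(1-\eps)r$.

Suppose that $i$ is the first index at which some vertex $v$ has $d_i(v)>D_i$. Let $s<i$ be the last index with $d_s(v)\le D_s/(1+\eps)$. It exists because $s=0$ qualifies. The $\ell=i-s-1$ rounds strictly between $s$ and $i$ are all critical for $v$. Put $G=\eps^2\Delta/(2k)-1$, which is positive. Then
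\[ \sum_{s<j<i}X_j(v)\le d_s(v)-d_i(v)<D_s-D_i-\frac{\eps D_s}{1+\eps}\le(1-2\eps)r\ell-G . \]
This is impossible for $\ell=0$. For fixed $v,s,i$ with $\ell\ge1$, the sum stochastically dominates a binomial variable with mean $(1-\eps)r\ell$. By the Chernoff bound, the displayed event has probability at most
\[ \exp\Big(-\frac{(\eps r\ell+G)^2}{2r\ell}\Big)\le\exp(-2\eps G). \]
A union bound over $v,s,i$ bounds the failure probability by $n(4k\Delta)^2\exp(2-\eps^3\Delta/k)$. This is at most $1/n$ for small $\alpha$, because $\Delta\ge(k/\alpha)\log n$, $k\le\Delta^\alpha$ and $\Delta\ge2^{1/\alpha}$.
\end{proof}

\end{document}
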